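\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\K}{\mathbb K}
\newcommand{\Z}{\mathbb Z}
\newcommand{\mc}{\mathcal}
\newcommand{\op}{\operatorname}
\newcommand{\MF}{\op{MF}}
\newcommand{\Perf}{\op{Perf}}
\newcommand{\KS}{\op{KS}}
\newcommand{\CO}{\op{CO}}
\newcommand{\OC}{\op{OC}}
\newcommand{\Jac}{\op{Jac}}
\newcommand{\m}{\mathfrak m}
\newcommand{\ip}[1]{\left\langle #1 \right\rangle}

\newtheorem*{udefinition}{Definition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{ucorollary}{Corollary}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{subsection}

\title[Closed strings determine D-branes]{Closed strings determine the D-branes of a Landau-Ginzburg model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
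\maketitle

\begin{abstract}
A Calabi-Yau $A_\infty$ category gives rise to a closed string theory. We prove a converse. Suppose that the spectrum of the big quantum product of a closed theory is smooth at some point. Then, once the parity of the dimension is fixed, only one non-zero Calabi-Yau category can be coupled to the theory at that point. It is the category of matrix factorisations of an isolated singularity, which is read off from the quantum product, and its Hochschild homology maps isomorphically to the closed states. For a symplectic manifold, under standard assumptions on open-closed Gromov-Witten theory, one Lagrangian with non-zero Floer cohomology at such a point therefore implies both homological mirror symmetry and Kontsevich's conjecture on Hochschild homology, for the corresponding summand of the Fukaya category.
\end{abstract}

\tableofcontents

\section{Introduction}

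Kontsevich \cite{kon} proposed that the enumerative form of mirror symmetry should follow from the homological form. Costello \cite{cos} supplied the mechanism. A Calabi-Yau $A_\infty$ category $A$ has a universal closed sector, whose homology is $HH_\ast(A)$, and this maps to the closed states of any open-closed theory with open sector $A$. Invariants of all genera can be extracted from it \cite{cos,ct}.

To compare these invariants with those of a given closed theory, one needs the map from $HH_\ast(A)$ to be an isomorphism. For the Fukaya category this is Conjecture 2 of \cite{cos}, which goes back to Kontsevich. It is asserted there only ``in good circumstances'', and one would like to know what these are. Behind it lies a question of Moore and Segal \cite{ms}: given a closed theory, which categories of D-branes can be coupled to it? They answered this when the closed states form a semisimple algebra.

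In this paper we answer it for closed theories of Landau-Ginzburg type. The hypothesis involves only the genus zero closed theory, and the category is not assumed to be smooth, or to be large. The conclusion is that the D-branes are matrix factorisations. Kontsevich's description of the branes of a Landau-Ginzburg model (see \cite{kl}) is thus forced by the axioms. In this setting the usual implication can be reversed: mirror symmetry for closed strings implies mirror symmetry for categories.

\subsection{Closed sectors}
Let $\K$ be an algebraically closed field of characteristic zero. Everything is $\Z/2$ graded.

Let $V$ be an even vector space with basis $e_1,\ldots,e_m$, and put $S=\K[[t_1,\ldots,t_m]]$. By a \emph{closed sector} we mean a commutative, associative, unital $S$-bilinear product on $\mc V=V[[t]]$. We think of $e_a$ as the vector field $\partial/\partial t_a$. The main example is big quantum cohomology. The surjection
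$$
S[p_1,\ldots,p_m]\to \mc V,\qquad p_a\mapsto e_a,
$$
embeds $\op{Spec}\mc V$ in the cotangent bundle of the $t$-space. We call this subscheme the \emph{spectrum}.

The ring $\mc V$ is a product of complete local rings $\mc O_\lambda$, one for each homomorphism $\lambda$ from the algebra $V=\mc V/(t)$ to $\K$. Write $V_\lambda=\mc O_\lambda/(t)$ for the corresponding summand of $V$.

\begin{udefinition}
$\lambda$ is a Landau-Ginzburg point if $\mc O_\lambda$ is a regular ring, and the two-form $\sum dt_a\wedge dp_a$ vanishes on it.
\end{udefinition}

For a Frobenius manifold the second condition follows from the first (lemma \ref{lagrangian}). Every semisimple point of a Frobenius manifold is therefore a Landau-Ginzburg point. In general $V_\lambda$ is far from semisimple. There is a power series $W\in\K[[x_1,\ldots,x_n]]$ with an isolated critical point, the generating function of the spectrum, such that $V_\lambda$ is the Jacobian ring $\Jac(W)$. We call $W$ the \emph{potential} at $\lambda$; it is constructed in section \ref{section spectrum}. Every isolated hypersurface singularity occurs. The relation between smooth spectra and singularities is well known \cite{her}.

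\subsection{Open sectors}
Let $A$ be a unital $A_\infty$ algebra. (A finite collection of D-branes gives such an algebra, by taking the endomorphisms of their sum.) A \emph{deformation} $\mc A$ of $A$ over $S$ is a curved $S$-linear $A_\infty$ structure $m(t)$ on $A[[t]]$, with the same unit, which reduces to $A$ at $t=0$. It has Kodaira-Spencer classes $[\partial m/\partial t_a]$ in the Hochschild cohomology $HH^\ast(\mc A/S)$.

\begin{udefinition}
A weak open sector at $\lambda$ is an algebra $A$ with a deformation $\mc A$ such that
\begin{enumerate}
\item the assignment $e_a\mapsto[\partial m/\partial t_a]$ defines a homomorphism of unital $S$-algebras $\KS:\mc O_\lambda\to HH^\ast(\mc A/S)$.
\end{enumerate}
Its reduction at $t=0$ is the closed-open map $\CO:V_\lambda\to HH^\ast(A)$.

Suppose $V_\lambda$ has a non-degenerate invariant pairing $(\ ,\ )$. An open sector at $\lambda$ is a weak open sector satisfying two more conditions.
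\begin{enumerate}
\setcounter{enumi}{1}
\item (Calabi-Yau condition.) $H^\ast(A)$ is finite dimensional, and there is given a homogeneous functional $\tau$ on $HH_\ast(A)$ such that $\tau([ab])$ is a non-degenerate pairing on $H^\ast(A)$.
\item (Cardy condition.) Define $\OC:HH_\ast(A)\to V_\lambda$ by $(\OC(\alpha),v)=\tau(\CO(v)\cap\alpha)$. Then $(\OC(\alpha),\OC(\beta))$ is a fixed non-zero multiple of the Mukai pairing $\ip{\alpha,\beta}$.
\end{enumerate}
\end{udefinition}

These are the relations which, in an open-closed theory, come from discs with interior marked points and from the annulus. The map $\OC$ is the map out of the universal closed sector mentioned above. We make no use of surfaces of higher genus.

\subsection{Statement of the main results}
Let $\MF(W)$ be the category of matrix factorisations of $W$, and let $A_W$ be the endomorphism algebra of its standard generator. Write $\Perf A$ for the split-closed triangulated envelope of $A$. All equivalences are quasi-equivalences of $A_\infty$ categories.

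\begin{thmA}
Let $\lambda$ be a Landau-Ginzburg point with potential $W$.
\begin{enumerate}
\item
For every weak open sector $A$ at $\lambda$, there is an $A_\infty$ algebra $D$ such that
$$
\Perf A\simeq\Perf(A_W\otimes D).
$$
Further, $HH^\ast(A)\cong V_\lambda\otimes HH^\ast(D)$, and $\CO(v)=v\otimes1$. In particular $\CO$ is injective unless $H^\ast(A)=0$.
\item
For every open sector $A$ at $\lambda$ with $H^\ast(A)\neq0$,
$$
\Perf A\simeq\MF(W)\quad\text{or}\quad\Perf A\simeq\MF(W+z^2).
$$
The case which occurs is the one in which the number of variables has the parity of $\tau$.
\item
For such an open sector, $A$ is homologically smooth, every non-zero object split-generates $\Perf A$, and the maps
$$
\OC:HH_\ast(A)\to V_\lambda,\qquad \CO:V_\lambda\to HH^\ast(A)
$$
are isomorphisms.
\end{enumerate}
\end{thmA}

\begin{ucorollary}
Let $X$ be a compact symplectic manifold whose Fukaya category satisfies the assumptions of section \ref{section fukaya}. Suppose the big quantum cohomology ring of $X$ is regular at $\lambda$, and that some Lagrangian brane supported at $\lambda$ has non-zero Floer cohomology. Then this brane split-generates the summand $\op{Fuk}(X)_\lambda$, the summand is a category of matrix factorisations determined by the genus zero Gromov-Witten invariants, and
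$$
HH_\ast(\op{Fuk}(X)_\lambda)\to QH^\ast(X)_\lambda
$$
is an isomorphism.
\end{ucorollary}

This does not settle Kontsevich's conjecture in general. We need one non-zero brane to start from. The regularity hypothesis excludes Calabi-Yau manifolds, where one brane need not generate. Also, we do not construct the Floer-theoretic structures, but assume them, as is done in \cite{cos}. Theorem A is purely algebraic, and does not depend on these assumptions.

\subsection{Relation with earlier work}
When $V_\lambda=\K$, part (1) is empty, and part (2) is essentially the theorem of Moore and Segal \cite{ms}. We use their argument, in lemma \ref{moore segal}, to dispose of the factor $D$.

Abouzaid's criterion \cite{abo}, in the form given by Sheridan \cite{she}, says that a collection of branes generates if $\CO$ is injective. Injectivity is automatic at a semisimple point. At other points, the results we know of require information about the open sector. Ganatra \cite{gan} and Sanda \cite{san} assume that it is homologically smooth, and Perutz and Sheridan \cite{pes} assume that it has a suitable mirror. For torus fibres and group orbits one uses their special geometry \cite{fooo,el,smi}. Similarly, Cho, Hong and Lau \cite{chl} obtain a potential from the deformations of a chosen Lagrangian. In theorem A the potential comes from the closed sector, and nothing needs to be computed about the branes.

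Our main construction is modelled on the Legendre transform of boundary conditions in Rozansky-Witten theory, described by Kapustin and Rozansky \cite{kr}. It is built from the Koszul factorisation used in Kn\"orrer periodicity \cite{kno}. Part (1) is a categorical analogue of the fact that a microdifferential system with regular singularities along a smooth Lagrangian is locally a sum of copies of a standard one.

\subsection{Outline of the proof of theorem A}
The spectrum is usually ramified over the $t$-space, but it is a graph over a different set of coordinates. So we exchange some parameters $y_i$ among the $t_a$ for their conjugate variables $x_i$. On a slice of the spectrum we then have $y_i=\partial W/\partial x_i$.

The same exchange can be made for $\mc A$. It produces a family of algebras $B$ over $\K[[x]]$, whose total algebra is quasi-isomorphic to $A$. The Kodaira-Spencer classes of the new family are $-y_i$. Condition (1) turns these into the \emph{scalars} $-\partial W/\partial x_i$. In characteristic zero, a family with scalar Kodaira-Spencer classes is constant apart from its curvature. Thus $A$ is the endomorphism algebra of a matrix factorisation of $W$ with coefficients in a fixed algebra $D$. Finally, the Cardy condition forces the Mukai pairing of $D$ to have rank one, and this makes $D$ trivial.

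\section{Examples and applications}

\subsection{Recognising matrix factorisations}
Let $A$ be a smooth algebra satisfying the Calabi-Yau condition (2). Suppose that $HH^\ast(A)$ is even and local. Since there is no odd cohomology, $A$ has an unobstructed versal deformation $\mc A$ over $S$, where $V=HH^\ast(A)$. For the same reason, the Kodaira-Spencer classes form a basis of $HH^\ast(\mc A/S)$. The cup product therefore defines a closed sector, with a single point $\lambda$.

\begin{corollary}\label{recognition}
$\Perf A$ is the category of matrix factorisations of an isolated hypersurface singularity if and only if $\lambda$ is a Landau-Ginzburg point.
\end{corollary}

The proof is in section \ref{section last}.

\subsection{The Fukaya category}\label{section fukaya}
Let $X$ be a compact symplectic manifold, and let $\K$ be an algebraically closed Novikov field. The big quantum product on $V=H^{even}(X,\K)$ defines a closed sector. We assume that, for each finite collection of branes with Floer algebra $A$, the following hold.
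\begin{itemize}
\item The bulk deformation of $A$ is defined over $S$, and its Kodaira-Spencer map is a unital ring homomorphism from the big quantum cohomology ring.
\item Poincar\'e duality on the branes gives a functional $\tau$ as in (2).
\item The open-closed map to $QH^\ast(X)$ is a module map, is dual to the closed-open map, and satisfies the Cardy condition.
\end{itemize}
These belong to the usual expectations for open-closed Gromov-Witten theory. See \cite{fooo,she,gps,hh} for statements of this kind, and for constructions in various settings.

We say the branes are \emph{supported at $\lambda$} if $\CO(v)-\lambda(v)$ has nilpotent image in $H^\ast(A)$ for all $v\in V$. Such branes form the category $\op{Fuk}(X)_\lambda$. We allow them to have scalar curvature, which is the same for all of them and is subtracted.

If the quantum product of $X$ agrees with that of the miniversal unfolding of a function with isolated critical points, then every point is a Landau-Ginzburg point. Thus closed string mirror symmetry implies homological mirror symmetry for each summand that is not zero. If no summand is zero, then Conjecture 2 of \cite{cos} holds for $X$. Perrin and Smirnov \cite{ps} have shown that the big quantum cohomology of every coadjoint variety is regular, so the corollary applies to all of these.

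\subsection{Isotropic Grassmannians}
Let $X=IG(2,2n)$, with $n\ge2$. This is a Fano manifold of complex dimension $4n-5$ and index $2n-1$. By \cite{cmps}, its big quantum cohomology is regular. At the point $\lambda=0$ where the Chern classes of the tautological bundle vanish, $V_0=\K[x]/x^{n-1}$.

Now $X$ is a hyperplane section of the Grassmannian $Gr(2,2n)$. The section defined by a two-form of rank $2n-2$ has a single node, so $X$ contains a Lagrangian sphere $L$. The Floer complex of $L$ is graded by $\Z/(4n-2)$, and has generators in degrees $0$ and $4n-5$. Its differential therefore vanishes. The two Chern classes, which have degrees $2$ and $4$, act on it by zero. So $L$ is a non-zero brane supported at $0$.

Under the assumptions above, $L$ split-generates $\op{Fuk}(X)_0$, and this category is equivalent to $\MF(x^n)$. No holomorphic disc has been counted.

\subsection{The need for smoothness}
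For the two-torus, the quantum product is the classical one, and the spectrum is not reduced. A non-contractible circle has non-zero Floer cohomology, but it does not generate. So the hypothesis on $\lambda$ cannot be omitted.

\subsection{Notation}
Units are strict, and Hochschild cochains are normalised. For a deformation over a power series ring, cochains are power series whose coefficients are cochains of the underlying space. Signs are chosen so that, for a curved dg algebra with curvature $h$ and an odd element $b$,
$$
\textstyle\sum_k m_k(b,\ldots,b)=h+db+b^2 .
$$

We write $R=\K[[x_1,\ldots,x_n]]$, with maximal ideal $\m$. Let $\Lambda$ be the exterior algebra on odd variables $\theta_1,\ldots,\theta_n$. The algebra $E=\op{End}(\Lambda)$ is generated by the $\theta_i$ and the operators $\partial_i=\partial/\partial\theta_i$. For $W\in\m^2$, choose $w_i\in\m$ with $W=\sum x_iw_i$. Then $A_W$ is $E\otimes R$, with differential the commutator with $\sum (x_i\partial_i+w_i\theta_i)$.

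We use the following results of Dyckerhoff \cite{dyc}, for $W$ with an isolated critical point. We have $\Perf A_W=\MF(W)$, and $A_W$ is smooth and proper. The action of scalars gives an isomorphism $\Jac(W)\to HH^\ast(A_W)$. The space $HH_\ast(A_W)$ has dimension $\mu=\dim\Jac(W)$ and the parity of $n$.

We also use the basic properties of the Mukai pairing on the Hochschild homology of a proper algebra \cite{shk}. It is Morita invariant, it is multiplicative for tensor products up to sign, and it is non-degenerate for smooth algebras. On the classes of $a,b\in H^\ast(A)$ it is, up to sign, the supertrace of the operator $c\mapsto\pm acb$ on $H^\ast(A)$.

\section{The spectrum in more detail}\label{section spectrum}

\subsection{Two remarks on the definitions}
Let $C_a$ be the matrix of multiplication by $e_a$. For a Frobenius manifold in flat coordinates, $\partial C_a/\partial t_b=\partial C_b/\partial t_a$. The next lemma is well known; compare \cite{her,hmt}.

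\begin{lemma}\label{lagrangian}
If this identity holds and $\mc O_\lambda$ is regular, then $\lambda$ is a Landau-Ginzburg point.
\end{lemma}
\begin{proof}
The ring $\mc O_\lambda$ is a domain, finite and free over $S$. So it becomes a product of fields over the algebraic closure of the fraction field of $S$. Let $\pi$ be the projector onto one factor. On this factor $p_a=\op{tr}(\pi C_a)$. A derivative of $\pi$ exchanges the image and kernel of $\pi$, and $C_a$ preserves both. Hence $\partial p_a/\partial t_b=\op{tr}(\pi\,\partial C_a/\partial t_b)$, which is symmetric in $a$ and $b$. Thus $\sum dt_a\wedge dp_a$ vanishes generically. As $\mc O_\lambda$ is regular, it vanishes.
\end{proof}

\begin{lemma}\label{support}
Let $\mc A$ be a deformation of $A$ for which $\KS:\mc V\to HH^\ast(\mc A/S)$ is a unital ring homomorphism. If $A$ is supported at $\lambda$, then $\KS$ factors through $\mc O_\lambda$.
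\end{lemma}
\begin{proof}
Let $\epsilon$ be the image under $\KS$ of the unit of $\mc O_\lambda$. Its image in $H^\ast(A)$ is idempotent and unipotent, and so equals $1$. Filter the Hochschild complex by length plus twice the order in $t$. This filtration is complete, and cup product with $\epsilon$ is the identity on the $E_1$ term. So $\epsilon$ is an invertible idempotent.
\end{proof}

\subsection{The potential}\label{section potential}
Let $\lambda$ be a Landau-Ginzburg point. The ring $\mc O_\lambda$ has dimension $m$, so the tangent space to the spectrum at $\lambda$ is a Lagrangian subspace. Any Lagrangian subspace is transverse to some coordinate Lagrangian subspace. So, after renumbering, there is an $n$ such that
$$
x_i=p_i-\lambda(e_i)\quad(i\le n),\qquad t_{n+1},\ldots,t_m
$$
are coordinates on $\mc O_\lambda$. Write $y_i=t_i$ for $i\le n$, and $T=\K[[y]]$.

Setting $t_{n+1}=\dots=t_m=0$ turns $\mc O_\lambda$ into $R=\K[[x]]$, a finite $T$-algebra. On $R$ we have $\sum dy_i\wedge dx_i=0$. So there is a unique $W\in\m^2$ with
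\begin{equation}\label{equation potential}
y_i=\partial W/\partial x_i .
\end{equation}
This is the potential. We have $V_\lambda=R/(y)=\Jac(W)$, so the critical point is isolated. The construction involves a choice of coordinates, and theorem A holds for each choice.

The map $T[x]\to R$ is surjective, by Nakayama's lemma. Let $J$ be its kernel, and let $U=\K[[x,y]]$. Completing at the origin gives $U/JU=R$. Therefore
\begin{equation}\label{equation ideal}
y_i-\partial W/\partial x_i\in JU .
\end{equation}

Now let $\mc A$ be a weak open sector at $\lambda$. Restrict it to $T$, and subtract the scalar $\sum_{i\le n}\lambda(e_i)y_i$ from its curvature. We keep the name $\mc A$ for the result, and write $k_i\in HH^\ast(\mc A/T)$ for its Kodaira-Spencer classes. Condition (1) gives
\begin{equation}\label{equation relations}
f(y,k)=0\quad\text{in }HH^\ast(\mc A/T),\quad\text{for all }f(y,x)\in J.
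\end{equation}
At $y=0$ the class $k_i$ reduces to $\CO(x_i)$, which is nilpotent.

\section{Some homological algebra for curved algebras}

\subsection{Twisting}
Let $C$ be a curved $A_\infty$ algebra and $b$ an odd element. Inserting $b$ into the operations in all possible ways gives a new structure $C_b$, provided that the sums converge. Its curvature is $\sum m_k(b,\ldots,b)$. If this vanishes, $b$ is a \emph{Maurer-Cartan element}. Maurer-Cartan elements are the objects of an $A_\infty$ category, in which $C_b$ is the endomorphism algebra of $b$.

Cochains can be twisted in the same way, and this gives a ring homomorphism $HH^\ast(C)\to HH^\ast(C_b)$. If the operations $m$ and the element $b$ depend on a parameter $z$, then
\begin{equation}\label{equation twist}
\frac{\partial (m_b)}{\partial z}=\Big(\frac{\partial m}{\partial z}\Big)_b\pm\Big[m_b,\frac{\partial b}{\partial z}\Big].
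\end{equation}
So twisting preserves Kodaira-Spencer classes. Note also that a scalar multiple of the unit has zero bracket with every normalised cochain. Adding one to the curvature does not change the Hochschild differential.

\subsection{Families with scalar Kodaira-Spencer classes}
Let $D$ be an $A_\infty$ algebra and $W\in\m^2$. Write $D^W$ for the constant family $D[[x]]$, with curvature $-W\cdot1$. A Maurer-Cartan element $\beta\in\m D[[x]]$ of $D^W$ is a matrix factorisation of $W$ with coefficients in $D$.

\begin{lemma}\label{trivial}
Let $B$ be a deformation of $D$ over $R$, without curvature. Suppose its Kodaira-Spencer classes in $HH^\ast(B/R)$ are the scalars $-\partial W/\partial x_i$. Then there is a Maurer-Cartan element $\beta$ of $D^W$ and an $R$-linear $A_\infty$ isomorphism $B\cong (D^W)_\beta$.
\end{lemma}
\begin{proof}
Let $m'=m^B+W\cdot1$. This is a curved deformation of $D$ whose Kodaira-Spencer classes vanish. So, if $\xi=\sum x_i\,\partial/\partial x_i$, then
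$$
\xi m'=[m',h]
$$
for some cochain $h$ vanishing at $x=0$. This property is preserved by gauge transformations $g=\exp(\gamma)$ with $\gamma$ vanishing at $x=0$, since these change $h$ by conjugation and by $(\xi g)g^{-1}$.

Suppose $m'=m^D+\nu$ modulo $\m^{N+1}$, where $\nu$ is homogeneous of degree $N\ge1$ in $x$. The degree $N$ part of the equation says $N\nu=[m^D,h_N]$. So the gauge transformation $\exp(\pm h_N/N)$ removes $\nu$. The product of these transformations over all $N$ converges, and takes $m'$ to the constant structure $m^D$.

It is generated by normalised cochains, so it is unital, and it takes $m^B=m'-W\cdot 1$ to $D^W$. Let $\beta$ be its component of length zero. Its other components form an $A_\infty$ isomorphism from $B$ to $(D^W)_\beta$. Since $B$ has no curvature, $\beta$ is a Maurer-Cartan element.
\end{proof}

\subsection{Killing the parameters}
Let $\mc C$ be a deformation of an algebra $C$ over $\K[[z_1,\ldots,z_n]]$. Let $\mc C[\theta]=\mc C\otimes\Lambda$, with the additional differential $d\theta_i=z_i$. This is the base change of $\mc C$ to the Koszul complex. Setting $z=\theta=0$ gives a strict map $\mc C[\theta]\to C$.

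\begin{lemma}\label{lift}
$\mc C[\theta]$ has a Maurer-Cartan element $b$ in the ideal $(z,\theta)$. For any such $b$, the map $\mc C[\theta]_b\to C$ is a quasi-isomorphism. Any two such elements are isomorphic as objects.
\end{lemma}
\begin{proof}
Filter by the powers $F^j$ of the ideal $(z,\theta)$. This filtration is complete. The $j$th graded piece is the tensor product of $C$ with the weight $j$ part of the Koszul complex, and so is acyclic for $j\ge1$.

Suppose $b\in F^1$, and the curvature of $\mc C[\theta]_b$ lies in $F^j$, with $j\ge1$. This holds for $b=0$ and $j=1$. By the first $A_\infty$ relation, the leading term of the curvature is closed. It is therefore exact, and a correction to $b$ in $F^j$ moves the curvature into $F^{j+1}$. In the limit we get a Maurer-Cartan element.

For any two such elements $b,b'$, the same filtration shows that $\op{Hom}(b,b')\to C$ is a quasi-isomorphism. So the functor from the category of these elements to the one-object category $C$ is cohomologically full and faithful. All objects have the same image, so they are isomorphic.
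\end{proof}

\subsection{Matrix factorisations with coefficients}
\begin{proposition}\label{morita}
Suppose $W$ has an isolated critical point. Let $\beta\in\m D[[x]]$ be a Maurer-Cartan element of $D^W$, and let $B=(D^W)_\beta$. If each $x_i$ is nilpotent in $H^\ast(B)$, then there is an $R$-linear equivalence
$$
\Perf B\simeq\Perf(A_W\otimes D).
$$
\end{proposition}
\begin{proof}
Work in the $R$-linear $A_\infty$ category whose objects are a finite dimensional graded space $M$ together with a Maurer-Cartan element of $D^W\otimes\op{End}(M)$ vanishing at $x=0$. Put $\kappa=\sum x_i\partial_i$ and $\omega=\sum w_i\theta_i$. Consider the three objects
$$
X=(\K,\beta),\qquad X'=(\Lambda,\kappa+\beta),\qquad Y=(\Lambda,\kappa+\omega).
$$

The object $X'$ is obtained from $X$ by taking the cones of $x_1,\ldots,x_n$ in turn. If an endomorphism $x$ satisfies $x^N=0$, then the object is a summand of the cone of $x^N$, and this cone is an iterated extension of cones of $x$. The scalars $x_i$ are nilpotent on $X$, and hence on each of the successive cones. So $X$ and $X'$ split-generate the same category.

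Since $[\kappa,\theta_i]=x_i$, the algebra $(D^W\otimes E)_\kappa$ contains $D^W[\theta]$ as a subalgebra. Both $\beta$ and $\omega$ are Maurer-Cartan elements of this subalgebra, and both lie in the ideal $(x,\theta)$. By lemma \ref{lift}, they are isomorphic. Hence $X'\cong Y$.

Finally, $\op{End}(Y)=D[[x]]\otimes_RA_W$. We claim that the inclusion of $D\otimes A_W$ is a quasi-isomorphism. Its cone becomes acyclic on tensoring with the Koszul complex of $x_1,\ldots,x_n$, because $x$ is a regular sequence on both sides and the two quotients agree. So the cone also becomes acyclic on tensoring with the Koszul complex of $x_1^N,\ldots,x_n^N$. For large $N$ the $x_i^N$ are exact in $A_W$, and so act null-homotopically on the cone. The cone is then a summand of this tensor product, and is acyclic.
\end{proof}

Take $D=\op{End}(M)$. The argument then shows that any non-zero matrix factorisation whose differential vanishes at the origin split-generates the standard generator. Every matrix factorisation is isomorphic to one whose differential vanishes at the origin. So we recover the known fact that every non-zero object split-generates $\MF(W)$.

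\section{The Legendre transform of an open sector}

\subsection{The construction}
Let $\mc A$ be the deformation of $A$ over $T$ from section \ref{section potential}. Let $P$ be the curved algebra $\mc A[[x]]$ over $U=\K[[x,y]]$, with its curvature changed to
$$
m_0(y)-\textstyle\sum x_iy_i\cdot1 .
$$
Put
$$
\delta=\textstyle\sum(y_i\partial_i+x_i\theta_i)\in U\otimes E.
$$
Then $\delta^2=\sum x_iy_i$, so $(P\otimes E)_\delta$ has curvature $m_0(y)$. Since $[\delta,\theta_i]=y_i$, it contains $\mc A[\theta]$ as a subalgebra. Choose a Maurer-Cartan element $b$ of $\mc A[\theta]$, as in lemma \ref{lift}, and define
$$
B=(P\otimes E)_{\delta+b}.
$$

To see that this makes sense, give $y_i$ and $\theta_i$ weight $1$, give $\partial_i$ weight $-1$, and give $A$ and $x_i$ weight $0$. The space $P\otimes E$ is the product of its components of weight $\ge-n$. The operations of $(P\otimes E)_\delta$ do not decrease weight, and $b$ has weight at least $1$. So the twist by $b$ converges.

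Thus $B$ is a $U$-linear $A_\infty$ algebra without curvature. We have strict maps
\begin{equation}\label{equation zigzag}
A\longleftarrow\mc A[\theta]_b\longrightarrow B.
\end{equation}

\begin{proposition}\label{quasi}
Both of these maps are quasi-isomorphisms.
\end{proposition}
\begin{proof}
For the first this is lemma \ref{lift}. For the second, use the spectral sequences of the weight filtrations.

On $B$, the part of the differential which preserves weight is the differential of $A$ plus the commutator with $\sum y_i\partial_i$. Write elements of $E$ with the $\theta$'s to the left of the $\partial$'s. This commutator is then the Koszul differential in the variables $y,\theta$. Therefore
$$
E_1=H^\ast(A)[[x]]\otimes\Lambda[\partial_1,\ldots,\partial_n]
$$
as an algebra. The differential $d_1$ is an $R$-linear derivation which raises weight by one. It kills $H^\ast(A)$, since $E_1$ has nothing in positive weight.

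As the unit of $A$ is strict, the differential of $1\otimes\partial_i$ in $B$ is $[\delta+b,\partial_i]$. Hence
$$
d_1\partial_i=x_i+a_i,
$$
where $\pm a_i\in H^\ast(A)$ is the class of the coefficient of $\theta_i$ in $b$. The coefficient of $y_i$ in the Maurer-Cartan equation for $b$ shows that $\pm a_i$ is the class of $\partial m_0/\partial y_i$ at $y=0$. This is the image of $\CO(x_i)$ in $H^\ast(A)$. So $a_i$ is even, central and nilpotent.

It follows that $x_i\mapsto x_i+a_i$ defines an automorphism of $H^\ast(A)[[x]]$. Thus $(E_1,d_1)$ is the Koszul complex of a regular sequence, and $E_2=H^\ast(A)$ in weight zero. The spectral sequence for $\mc A[\theta]_b$ has the same $E_2$ term, and the map between them is the identity. Both filtrations are complete and exhaustive, so the map is a quasi-isomorphism.
\end{proof}

\subsection{The Kodaira-Spencer classes of the transform}
Now forget that $B$ is linear in $y$. Regard it as a deformation over $R=\K[[x]]$ of the algebra
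$$
D=B/\m B.
$$
A $T$-linear cochain of $\mc A$ can be extended to $P\otimes E$, twisted by $\delta+b$, and then regarded as an $R$-linear cochain of $B$. This defines a ring homomorphism
$$
\rho:HH^\ast(\mc A/T)\to HH^\ast(B/R).
$$
The operations of $B$ are $U$-linear, so elements of $U$ are Hochschild cocycles. This makes $HH^\ast(B/R)$ a $U$-algebra, and $\rho$ is $T$-linear.

\begin{proposition}\label{scalar}
In $HH^\ast(B/R)$ we have
$$
\rho(k_i)=x_i,\qquad \Big[\frac{\partial m^B}{\partial x_i}\Big]=-\frac{\partial W}{\partial x_i}.
$$
\end{proposition}
\begin{proof}
Apply \eqref{equation twist} to the definition of $P$. We find
$$
\Big[\frac{\partial m^B}{\partial y_i}\Big]=\rho(k_i)-x_i,\qquad\Big[\frac{\partial m^B}{\partial x_i}\Big]=-y_i .
$$
The operator $\partial/\partial y_i$ on $B$ is $R$-linear and kills the unit. It is therefore a normalised cochain of length one. By the Leibniz rule, its coboundary is $\pm\partial m^B/\partial y_i$. So the first class vanishes, and $\rho(k_i)=x_i$.

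Apply $\rho$ to the relations \eqref{equation relations}. This shows that every $f(y,x)\in J$ is zero in the $U$-algebra $HH^\ast(B/R)$. The whole ideal $JU$ is then zero there. By \eqref{equation ideal}, $y_i=\partial W/\partial x_i$ in $HH^\ast(B/R)$, which gives the second formula.
\end{proof}

\section{Proof of the main results}

\subsection{Weak open sectors}
We first identify the closed-open map in terms of $B$. The cocycle $\partial m/\partial y_i$ of $\mc A$ induces a cocycle on each of the three algebras in \eqref{equation zigzag}, and these commute strictly with both maps. So, under the isomorphism $HH^\ast(A)\cong HH^\ast(B)$ given by proposition \ref{quasi}, the class $\CO(x_i)$ corresponds to the image of $\rho(k_i)$. By proposition \ref{scalar}, this is the scalar $x_i$. In particular $x_i$ is nilpotent in $H^\ast(B)$.

By proposition \ref{scalar} and lemma \ref{trivial}, $B\cong(D^W)_\beta$ for some $\beta$. Proposition \ref{morita} now gives
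$$
\Perf A\simeq\Perf B\simeq\Perf(A_W\otimes D).
$$
Since $A_W$ is smooth and proper, the K\"unneth formula holds for Hochschild cohomology:
$$
HH^\ast(A)\cong HH^\ast(A_W)\otimes HH^\ast(D)=\Jac(W)\otimes HH^\ast(D).
$$
The second equivalence above is $R$-linear, so $\CO(x_i)=x_i\otimes1$. The $x_i$ generate $V_\lambda=\Jac(W)$, so $\CO(v)=v\otimes1$ for all $v$. If $H^\ast(A)\ne0$, then $H^\ast(D)\neq0$, so that $1\neq0$ in $HH^\ast(D)$, and $\CO$ is injective. This proves part (1) of theorem A.

\subsection{The Cardy condition}
The following lemma is the argument of Moore and Segal \cite{ms}.

\begin{lemma}\label{moore segal}
Let $D$ be an $A_\infty$ algebra whose cohomology $H$ is finite dimensional and non-zero. Let $\ell$ be a homogeneous functional on $HH_\ast(D)$ such that $\ell([ab])$ is non-degenerate on $H$. Suppose the Mukai pairing of $D$ is a non-zero multiple of $\ell\otimes\ell$. Then $D$ is Morita equivalent to $\K$, or to the Clifford algebra $Cl_1$ on one odd generator.
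\end{lemma}
\begin{proof}
For homogeneous $a,b\in H$, the supertrace of $c\mapsto\pm acb$ is a non-zero multiple of $\ell([a])\ell([b])$. Choose $b$ with $\ell([b])\neq0$. If $a$ lies in the radical of $H$, the operator is nilpotent, so $\ell([a])=0$. The radical is an ideal, so it is zero, by non-degeneracy. Thus $H$ is semisimple.

If $H$ had two blocks, we could choose $a$ in one and $b$ in the other with $\ell([a])\ell([b])\ne0$. The operator would then be zero, which is a contradiction. So $H$ is a simple superalgebra: a matrix algebra over $\K$ or over $Cl_1$. Such an algebra has no Hochschild cohomology in positive length. Hence $D$ is formal, and the result follows.
\end{proof}

Now let $A$ be an open sector with $H^\ast(A)\neq0$. Condition (2) says that $\tau$ defines a quasi-isomorphism of bimodules from $A$ to a shift of its dual. This has two consequences. Firstly, the pairing defined by $\tau$ is non-degenerate on the endomorphisms of every object of $\Perf A$. Applying this to the object with endomorphism algebra $A_W\otimes D$, we see that $H^\ast(D)$ is finite dimensional. Secondly, $\varphi\mapsto\tau(\varphi\cap-)$ identifies $HH^\ast(A)$ with the dual of $HH_\ast(A)$. As $\CO$ is injective, $\OC$ is surjective.

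By the Cardy condition, the left and right kernels of the Mukai pairing of $A$ are both equal to $\ker\OC$. This subspace has codimension $\mu$. On the other hand,
$$
HH_\ast(A)=HH_\ast(A_W)\otimes HH_\ast(D),
$$
and the Mukai pairing of $A_W$ is non-degenerate of rank $\mu$. It follows that the Mukai pairing of $D$ has rank one, and that its left and right kernels agree. So it is a non-zero multiple of $\ell\otimes\ell$, for a homogeneous functional $\ell$, and
$$
\ker\OC=HH_\ast(A_W)\otimes\ker\ell .
$$

Since $\tau(\alpha)=(\OC(\alpha),1)$, the functional $\tau$ vanishes on this subspace. Hence $\tau=\tau'\otimes\ell$ for some $\tau'$. The pairing defined by $\tau$ on $H^\ast(A_W)\otimes H^\ast(D)$ is non-degenerate, so the pairing defined by $\ell$ on $H^\ast(D)$ is also non-degenerate.

By lemma \ref{moore segal}, $D$ is Morita equivalent to $\K$ or to $Cl_1$. The latter is the endomorphism algebra of the generator of $\MF(z^2)$. Therefore $\Perf A$ is $\MF(W)$ or $\MF(W+z^2)$. In either case $HH_\ast(A)$ has the parity of the number of variables, and $\tau$ is a non-zero functional on it. This proves part (2).

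It follows that $A$ is smooth, and that every non-zero object split-generates. Both $HH_\ast(A)$ and $HH^\ast(A)$ have dimension $\mu=\dim V_\lambda$. So the surjection $\OC$ and the injection $\CO$ are isomorphisms. This completes the proof of theorem A.

\subsection{The corollaries}\label{section last}
\begin{proof}[Proof of corollary \ref{recognition}]
Suppose $\lambda$ is a Landau-Ginzburg point. The versal deformation is a weak open sector, for which $\CO$ is an isomorphism. By theorem A(1), $\Perf A\simeq\Perf(A_W\otimes D)$ with $HH^\ast(D)=\K$. Since $HH^\ast(A)$ is dual to $HH_\ast(A)$, the space $HH_\ast(D)$ is one dimensional. Let $\ell$ be a non-zero functional on it. The Mukai pairing of $A$ is non-degenerate, so that of $D$ is a non-zero multiple of $\ell\otimes\ell$. Also $\tau=\tau'\otimes\ell$. Lemma \ref{moore segal} applies as before.

Conversely, let $\phi_a$ be a basis of $\Jac(W)$. The curvature $\sum t_a\phi_a$ defines a versal deformation of $A_W$. Its Hochschild cohomology is the relative Jacobian ring of $W-\sum t_a\phi_a$. The spectrum is thus the critical locus of a miniversal unfolding, which is a smooth Lagrangian \cite{her}.
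\end{proof}

\begin{proof}[Proof of the corollary in the introduction]
By lemma \ref{lagrangian}, $\lambda$ is a Landau-Ginzburg point.

The $\lambda$-summand of quantum cohomology has no odd part; this is an observation of \cite{hmt}. Indeed, if $a,b$ are odd elements of the summand over $S$, then their quantum product is an element of square zero in the domain $\mc O_\lambda$. So the product vanishes, and therefore so does the Poincar\'e pairing of $a$ and $b$. As the pairing is non-degenerate on the summand, the odd part is zero. Thus $QH^\ast(X)_\lambda=V_\lambda$.

Take any finite collection of branes supported at $\lambda$ which includes the given one. By lemma \ref{support} and the assumptions of section \ref{section fukaya}, its Floer algebra is a non-zero open sector at $\lambda$. By theorem A, the given brane split-generates the collection. It therefore split-generates $\op{Fuk}(X)_\lambda$, and the remaining statements are parts (2) and (3) of the theorem.
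\end{proof}

\end{document}
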